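\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\bL}{\overline{\mathcal{L}}}
\newcommand{\bLam}{\overline{\Lambda}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\underline{1}}
\newcommand{\tens}{\otimes}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title{Braided Fourier Transform and Invariants of 4-Dimensional 2-Handlebodies}
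\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the invariants of 4-dimensional 2-handlebodies that Bobtcheva--Messia and Beliakova--De Renzi attach to a unimodular finite ribbon category. They are unchanged by handle moves of index at most 2. It has been an open question whether they can separate diffeomorphic handlebodies, as their proposed use for the Gompf and Andrews--Curtis problems requires. We prove that they cannot, for any such category and in any characteristic. More strongly, they are invariant under smooth $s$-cobordism relative to the boundary, so they also do not separate homeomorphic simply connected handlebodies. The proof uses braided Fourier transform to factor the integral of the coend into two parts. One lives on a self-dual quotient, where 3-handles can be cancelled. The other is a top form, which transforms by a Jacobian.
\end{abstract}

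\maketitle

\section{Introduction}

A 4-dimensional 2-handlebody is built from a ball by attaching 1- and 2-handles. Two of them are \emph{2-equivalent} if they are related by isotopies, handle slides and the creation or cancellation of 1/2-handle pairs. Diffeomorphic 2-handlebodies are related by these moves together with 2/3-pairs, and it is an old problem whether the latter can be avoided. Gompf \cite{Gom} conjectured that they cannot, for certain decompositions of the 4-ball whose presentations of the trivial group are potential counterexamples to the Andrews--Curtis conjecture \cite{AC}.

Quantum topology supplies invariants made for this problem. Bobtcheva and Messia \cite{BM} obtained an invariant of 2-equivalence from any finite-dimensional unimodular ribbon Hopf algebra. Beliakova and De Renzi \cite{BD}, building on \cite{BP}, extended it to an invariant $J=J_\CC$ for any unimodular finite ribbon category $\CC$, and pointed out its potential to detect diffeomorphisms which are not 2-equivalences. Whether this ever happens was left open.

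A negative answer is known when the effect of a 2/3-pair can be undone. This covers factorisable $\CC$, where $J$ depends only on the boundary and signature \cite{BD}. It also covers the `chromatic non-degenerate' categories of \cite{CGHP}, where $J$ extends to a partially defined 4-dimensional field theory. Related limitations appear in \cite{Reu} for semisimple field theories and in \cite{BQ,BLM,KKN} for 2-complexes. These arguments do not reach the remaining categories, for instance those whose transparent objects are the representations of a supergroup with odd directions or of a non-reduced group scheme. There, summing with $S^2\times D^2$, $S^2\times S^2$ or $\pm\mathbb{CP}^2$ multiplies $J$ by zero, see Remark~\ref{vanish}.

We settle the question for all $\CC$. Theorem~\ref{main} says that
\[ J(W,T)=J(W',T)\]
whenever the 2-handlebodies $W,W'$ are smoothly $s$-cobordant relative to the boundary, and in particular whenever they are diffeomorphic. Here $T$ is an arbitrary tangle in the boundary, so the result includes coloured ribbon graphs and their renormalisations by modified traces. It follows that $J$ also misses all simply connected exotic pairs.

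Part of the method resembles Majid's construction \cite{Maj} of the Hodge star. There one divides a braided Hopf algebra by the kernel of its pairing, takes the top form as integral, and obtains Poincar\'e duality from the invertibility of the braided Fourier transform. We use this invertibility, and the view of an integral as a top form, in studying the coend $\CL$ of $\CC$, whose integral $\Lambda$ is the colour of a 2-handle. The kernel of its pairing is generated by a commutative Hopf subalgebra $Z$, and the integral factorises as
\[ \Lambda=\bLam\,\delta.\]
Here $\bLam$ is the integral of the self-dual quotient $\bL$ and $\delta$ is the top form of $Z$. In characteristic zero, $\delta$ is the volume form of an exterior algebra. The factor $\delta$ is what makes the stabilisations vanish, so we treat the two factors separately. Fourier duality on $\bL$ cancels 3-handles, while $\delta$ sees only the cellular chain complex. Under handle moves the two factors change by mutually inverse Jacobians.

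Section~2 contains the algebra. Section~3 separates $J$ into its two factors and follows the first through the handle moves. Section~4 proves the theorem and gives its consequences.

Throughout, $\CC$ is a unimodular finite ribbon category over an algebraically closed field of any characteristic, with braiding $\Psi$, twist $\theta$ and unit object $\one$. An object is \emph{transparent} if its double braiding with every object is the identity. These objects form a finite symmetric tensor category $\CE$. We sometimes write morphisms on `elements', and we move transparent tensor factors past other factors without comment. We write $H^+$ for the kernel of the counit of a Hopf algebra $H$.

\section{Braided Fourier transform on the coend}

\subsection{Integrals and the coend}

We first recall some facts from \cite{LM,Lyu,BKLT}. Let $H$ be a Hopf algebra in $\CC$. The largest subobject of $H$ killed by left multiplication by $H^+$ is invertible, and its inclusion is a left integral \emph{in} $H$. Dually, an integral \emph{on} $H$ is a morphism $\xi:H\tens Y\to\one$, with $Y$ invertible, such that $(\id\tens\xi)(\Delta\tens\id)=\eta\xi$. A nonzero one exists. If we write it as $\int:H\to Y^*$, then the braided Fourier transform
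\[ \CF=(\textstyle\int\cdot\tens\id)(\id\tens\coev):H\to Y^*\tens H^*\]
is invertible. For a braided exterior algebra this is the Hodge star of \cite{Maj}, up to the metric. We use it in the form
\begin{equation}\label{PD}
\text{a nonzero integral on $H$ does not vanish on any nonzero ideal.}
\end{equation}

Let $\CL$ be the coend of $\CC$, with universal dinatural maps $i_X:X^*\tens X\to\CL$. It is a Hopf algebra which coacts naturally on every object, by $\rho_X=(\id\tens i_X)(\coev\tens\id)$, and $\rho_\CL$ is the adjoint coaction. It has a Hopf pairing $\omega$ and a form $t$ such that
\begin{equation}\label{mono}
(\Psi_{Y,X}\Psi_{X,Y})^{-1}=(\id\tens\id\tens\omega)(\id\tens\Psi_{\CL,Y}\tens\id)(\rho_X\tens\rho_Y),\qquad \theta_X=(\id\tens t)\rho_X.
\end{equation}
Every morphism $\CL\to\one$ is central under convolution. Since $\CC$ is unimodular and ribbon, there are two-sided integrals $\Lambda:\one\to\CL$ and $\lambda:\CL\to\one$ with $S\Lambda=\Lambda$ and $\lambda\Lambda=1$, see \cite{BD}.

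\subsection{The self-dual quotient}

Let $Z\subseteq\CL$ be the sum of the images of the $i_X$ with $X$ transparent. It is a commutative Hopf algebra in $\CE$ and is central in $\CL$. The pairing $\omega$ equals $\eps\tens\eps$ on $Z\tens\CL$ and on $\CL\tens Z$. Hence
\[ p:\CL\to\bL:=\CL/\CL Z^+\]
is a map of Hopf algebras and $\omega$ descends to $\bL$. Part (1) below can also be extracted from \cite{Shi}. We give a direct proof by Fourier transform.

\begin{lemma}\label{selfdual}
{\rm(1)} The pairing $\omega$ is nondegenerate on $\bL$.

{\rm(2)} If $\xi:\bL\tens Y\to\one$ is an integral on $\bL$, then
\[ E_\xi=(\id\tens\xi)(\id\tens p\tens\id)(\Delta\tens\id):\CL\tens Y\to\CL\]
takes values in $Z$.
\end{lemma}
\proof
Let $Q$ be the quotient of $\CL$ by the left kernel of $\omega$. It is a quotient Hopf algebra of $\bL$. Let $\xi$ be a nonzero integral on $Q$. We pull it back to $\CL$ and form $E_\xi$ as above. For any object $X$ we have
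\[ E_\xi(i_X\tens\id)=i_X(\id\tens e_X),\qquad e_X=(\id\tens\xi)(\rho_X\tens\id):X\tens Y\to X.\]
Because $\xi$ is an integral, $Q$ coacts trivially on the image $X_0$ of $e_X$. By (\ref{mono}), $X_0$ is transparent. By dinaturality, the restriction of $i_X$ to $X^*\tens X_0$ factors through $i_{X_0}$. So $E_\xi$ takes values in $Z$.

Since $p=\eta\eps$ on $Z$, we get $pE_\xi=\eta\eps E_\xi=\eta\xi$. This says that the pullback of $\xi$ to $\bL$ is an integral on $\bL$. It is nonzero and vanishes on the ideal $\ker(\bL\to Q)$, so this ideal is zero by (\ref{PD}). Thus $\bL=Q$, which gives (2). The map $\bL\to\bL^*$ given by $\omega$ is now a monomorphism between objects of equal length, which gives (1).
\endproof

Write $\delta:K^*\to Z$ for the integral in $Z$. Here $K$ is invertible and transparent. Hence $\rho_K=\id\tens\kappa$ and $\rho_{K^*}=\id\tens\kappa^{-1}$ for some $\kappa:\one\to Z$. Also $S\delta=s\delta$ for a nonzero scalar $s$. Multiplication by $\delta$ kills $\CL Z^+$, so it defines a morphism $j:\bL\tens K^*\to\CL$.

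\begin{proposition}\label{factor}
There is a two-sided integral $\bLam:K\to\bL$ with
\[ \Lambda=j(\bLam\tens\id)\coev_K,\qquad S\bLam=s^{-1}\bLam.\]
Moreover $\xi=\omega(\id\tens\bLam):\bL\tens K\to\one$ is a nonzero integral on $\bL$, and $\omega(\bLam\tens\bLam)\ne0$.
\end{proposition}
\proof
The map $j$ is left $\CL$-linear. It is left $\bL$-colinear because $p=\eta\eps$ on $Z$. So $\ker j$ is a Hopf submodule of $\bL\tens K^*$. As $K^*$ is simple and $j\neq0$, the fundamental theorem of Hopf modules gives $\ker j=0$.

Hence $j$ sends the left integral in $\bL$, tensored with $K^*$, to a nonzero left integral in $\CL$. This identifies the object of integrals of $\bL$ with $K$, and we normalise $\bLam$ by the stated formula. Since $Z$ is central, $j$ is also right linear and $Sj=s\,j(S\tens\id)$. So $\bLam$ is two-sided, and $S\Lambda=\Lambda$ gives $S\bLam=s^{-1}\bLam$.

A nondegenerate Hopf pairing turns a two-sided integral in $\bL$ into a nonzero integral on $\bL$. The last claim follows from (\ref{PD}), as the image of $\bLam$ is an ideal.
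\endproof

From now on $\xi$ denotes this integral.

\subsection{Top forms and Jacobians}

Put $Z_n=Z^{\tens n}$ and $\fm=Z_n^+$. The integral in $Z_n$ is $\delta^{\tens n}$. We show that it is a top form for the $\fm$-adic filtration. We use the theorem of \cite{CST} that an algebra in a finite tensor category with no nonzero nilpotent ideal is a finite product of simple algebras.

\begin{lemma}\label{top}
There are an idempotent $e:\one\to Z_n$ with $\eps e=1$ and an integer $d\geq0$ such that $e\fm^{d+1}=0$ and $e\fm^d$ is the image of $\delta^{\tens n}$.
\end{lemma}
\proof
Let $\mathfrak r$ be the largest nilpotent ideal of $Z_n$. The counit is the projection onto one simple factor of $Z_n/\mathfrak r$. Let $\fm'$ be the preimage of that factor. Then $\fm+\fm'=Z_n$ and $\fm\fm'\subseteq\mathfrak r$, so $Z_n=\fm'^N\oplus\fm^N$ for large $N$. Let $e$ be the component of the unit in $\fm'^N$, and let $d$ be maximal with $e\fm^d\neq0$. This subobject is killed by $\fm$, so it lies in the image of the integral. That image is simple, so they are equal.
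\endproof

For a commutative algebra $A$ in $\CE$, let $G(A)$ be the group of algebra maps $Z\to A$ under convolution. For $g=(g_1,\dots,g_n)\in G(A)^n$ put
\[ \delta(g)=(g_1\delta)\cdots(g_n\delta):K^{*\tens n}\to A,\]
and let $I(g)$ be the ideal generated by the $g_i(Z^+)$. Then $I(g)\delta(g)=0$. Also $I(g)$ is the smallest ideal modulo which all the $g_i$ equal $1$.

Let $y_1,\dots,y_n\in G(A\tens Z_n)$ be the inclusions of the $n$ copies of $Z$. A \emph{word} is a product of conjugates $h^{-1}y_i^{\pm1}h$ with $h\in G(A)$. Its \emph{linear part} is the corresponding sum of terms $\pm y_ih$ in the free $\Z[G(A)]$-module on the $y_i$. The linear part of an $n$-tuple of words is an $n\times n$ matrix.

\begin{proposition}\label{jac}
For an $n$-tuple $w$ of words, there is a unique $\Jac(w)\in\Hom(\one,A)$ with
\[ e\,\delta(w)=\Jac(w)\,\delta(y).\]
It is natural in $A$ and has the following properties.
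\begin{enumerate}
\item It depends only on the linear part of $w$, and is multiplicative under substitution.
\item Suppose $w_i$ has linear part $y_i$ for all $i$ in some set $P$. Then $\Jac(w)$ is the Jacobian of the remaining words with the letters $y_i$, $i\in P$, set to $1$.
\item The substitutions $y_1\mapsto y_1y_2$, $y_1\mapsto y_1^{-1}$, $y_1\leftrightarrow y_2$ and $y_1\mapsto h^{-1}y_1h$ have Jacobians $1$, $s$, $\Psi_{K^*,K^*}=\pm1$ and $h\kappa^{-1}$ respectively.
\item If $r\in G(A)^n$, $r'=w(r)$ and $I(r')=I(r)$, then $\delta(r')=\Jac(w)\,\delta(r)$.
\end{enumerate}
\end{proposition}
\proof
The tuple $w$ is an algebra map $Z_n\to A\tens Z_n$ which sends $\fm$ into $A\tens\fm$. It therefore sends $\fm^d$ into $A\tens\fm^d$, and Lemma~\ref{top} gives existence and uniqueness. Naturality is clear. The map $w$ preserves every power of $\fm$, so it descends to $Z_n/\fm^N\cong eZ_n$ for large $N$. This gives multiplicativity.

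The map induced by $w$ on $\fm^d/\fm^{d+1}$ is determined by $w$ modulo $\fm^2$. The kernel of $G(A\tens Z_n/\fm^2)\to G(A)$ is abelian, since convolution adds derivations with values in a square-zero ideal. So $w$ modulo $\fm^2$ is determined by its linear part. This proves (1).

For (2), we may assume $w_i=y_i$ for $i\in P$ by (1). Then $\delta(w)$ contains the factors $y_i\delta$, which kill $y_i(Z^+)$. So we may set these $y_i$ to $1$ in the other factors.

In (3), the first value follows from (2), and the next two from the definitions. The last holds because the adjoint coaction on $Z$ is $\rho_Z$, which restricts to $\rho_{K^*}$ on the integral.

For (4), substitute $y=r$ to get $e(r)\delta(r')=\Jac(w)\delta(r)$. Now $e(r)\equiv1$ modulo $I(r)=I(r')$, and this ideal kills $\delta(r')$.
\endproof

\section{The reduced invariant of a Kirby diagram}

\subsection{Bottom tangles and the invariant $J$}

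All manifolds are smooth, compact and oriented. We regard a 2-handlebody $W$ as $B\times[0,1]$ with 1- and 2-handles attached, where $B\subset\partial W$ is a fixed 3-ball. Let $V\subseteq W$ be the part without the 2-handles. A \emph{bottom tangle} \cite{Hab} in $\partial V$ or $\partial W$ is a family of framed oriented arcs outside $B$ whose endpoints lie in adjacent pairs along a line in $\partial B$.

Let $T$ be an $n$-component bottom tangle in $\partial V$, and draw the 1-handles as dotted circles. Colour the components by objects $X_1,\dots,X_n$. Wherever strands with tensor product $Y$ pass through a dotted circle, insert $(\id\tens\lambda)\rho_Y$. The resulting morphisms $\bigotimes_i X_i^*\tens X_i\to\one$ are dinatural, and so define
\[ \phi_T:\CL^{\tens n}\to\one.\]
This is unchanged by isotopy in $\partial V$ and by slides of 1-handles \cite{BM,BD}. The structure maps of $\CL$ are defined by the same kind of pictures, which gives the following rules, cf.\ \cite{Hab}.
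\begin{enumerate}
\item[(R1)] Doubling a component composes $\phi_T$ with the product. Deleting a component composes it with the unit.
\item[(R2)] Joining two adjacent components end to end composes $\phi_T$ with $\Delta$. Reversing a component composes it with $S^{\pm1}$. Interchanging the feet of two adjacent components composes it with $\Psi^{\pm1}$. A split component with one positive kink contributes $t$.
\item[(R3)] Adding a small, suitably oriented 0-framed meridian near the end of a component composes $\phi_T$ with $(\id\tens\omega)(\Delta\tens\id)$.
\item[(R4)] If $T'$ is obtained from $T$ by leading both ends of one component along a further component $\beta$, then $\phi_{T'}=\phi_{T\cup\beta}\circ\rho_\CL$, where $\rho_\CL$ acts on the input of that component.
\end{enumerate}

Now let $T$ be a $b$-component bottom tangle in $\partial W$. A \emph{diagram} $D$ of $(W,T)$ is a bottom tangle $L\cup T$ in $\partial V$, where $L$ consists of the $n$ attaching circles of the 2-handles. These are ordered, oriented and joined to $B$ by \emph{base arcs}. The invariant of \cite{BM,BD} is
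\[ J(W,T)=\phi_{L\cup T}(\Lambda^{\tens n}\tens\id):\CL^{\tens b}\to\one,\]
and it depends only on the 2-equivalence class of $(W,T)$. For empty $T$ it is the scalar $J(W)$. Any $\CC$-coloured ribbon graph in $\partial W$ can be pulled into a position with all its coupons in $B$. Its evaluation, including the cut-open version used with modified traces, is then obtained from some $J(W,T)$ by composition.

\subsection{Separating the two factors}

Consider single components in $\partial V$ up to isotopy and crossing changes. Their classes form a group $F$ under joining. Fix components $x_1,\dots,x_a$ which freely generate $\pi_1(\partial V)=\pi_1(V)$. A self-crossing change alters the framing by $2$, so
\[ F=\pi_1(V)\times\langle\tau\rangle,\]
where $\tau$ is the class of a kink and has order $2$.

Put $O=Z^{\tens a}$. On $\CE$ the twist is monoidal and squares to the identity. Hence $t|_Z$ is an algebra map, and it is central and of order at most $2$ under convolution. So there is a homomorphism $F\to G(O)$ which sends $x_i$ to the inclusion of the $i$th factor and $\tau$ to $\eta t|_Z$. We use the same letter for an element of $F$ and its image. We add the $x_i$ to every tangle and restrict their inputs to $Z$, so that $\phi_T$ acquires a first input $\zeta\in O$. Its previous value is recovered at $\zeta=1$.

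\begin{lemma}\label{wilson}
If $\beta$ is a component of class $g\in F$, then $\phi_{\beta\cup T}(\zeta\tens z\tens\ \cdot\ )=\phi_T(\zeta\,g(z)\tens\ \cdot\ )$ for $z\in Z$.
\end{lemma}
\proof
An input from $Z$ colours $\beta$ by transparent objects, so crossing changes involving $\beta$ have no effect. The same holds for the $x_i$. We may therefore replace $\beta$ by a join of parallel copies of the $x_i$, their reverses and a kink. Now apply (R1) and (R2).
\endproof

For a diagram $D$, let $r=(r_1,\dots,r_n)\in F^n$ be the classes of the components of $L$. We call them the \emph{relators}. Put
\[ I=I(r),\qquad R=O/I.\]
The annihilator $\Ann(I)\subseteq O$ is an $R$-module and contains the image of $\delta(r)$.

\begin{proposition}\label{split}
For $\zeta\in\Ann(I)$, the map $\phi_{L\cup T}$ descends to $\bL$ in each input belonging to $L$. Inserting $\bLam$ in these inputs gives a morphism
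\[ f_D:\Ann(I)\tens K^{\tens n}\tens\CL^{\tens b}\to\one.\]
For $\zeta:K^{*\tens n}\to\Ann(I)$, let $f_D[\zeta]:\CL^{\tens b}\to\one$ be the result of inserting $\zeta$ and contracting the $K$ with the $K^*$. Then
\[ J(W,T)=f_D[\delta(r)].\]
\end{proposition}
\proof
By (R1) and Lemma~\ref{wilson}, multiplying the input of $L_i$ by $z\in Z$ has the same effect as multiplying $\zeta$ by $r_i(z)$. If $z\in Z^+$ and $\zeta\in\Ann(I)$, this gives zero, so $\phi_{L\cup T}$ descends.

Next take $\zeta=1$ and multiply every input of $L$ by $\delta$. By the same rule, $\phi_{L\cup T}\circ(j^{\tens n}\tens\id)$ is the descended map evaluated at $\zeta=\delta(r)$. Now use Proposition~\ref{factor}.
\endproof

\begin{remark}\label{vanish}
A trivial relator contributes the factor $\eps\delta$ to $\delta(r)$. A relator $\tau$ contributes $t\delta$, which can be nonzero only if $t=\eps$ on $Z$. So if $\eps\delta=0$, then $J$ vanishes after any of the stabilisations mentioned in the introduction, whatever $T$ is. The reduced invariant $f_D$ does not have this defect.
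\end{remark}

\subsection{Handle moves}

Let $\pi=\pi_1(W)$. The relators are trivial in $G(R)$ and $\tau$ is central. So the conjugation action of $F$ on the groups $G(R\tens Z_n)$ factors through $\pi$. By Proposition~\ref{jac}(1), every square matrix $N$ over $\Z\pi$ has a Jacobian $\Jac(N)\in\Hom(\one,R)$. A diagram provides a basis of the cellular chain group $C_2(\widetilde W)$ over $\Z\pi$.

\begin{proposition}\label{moves}
Let $D'$ be obtained from $D$ by a sequence of the following moves: isotopies, slides of 1-handles, slides of any component over a 2-handle, and changes in the order, orientation or base arcs of the 2-handles. Then:
\begin{enumerate}
\item $I(r')=I(r)$, and the classes of the components of $T$ are unchanged in $G(R)$;
\item $r'=\sigma(r)$ in $F$, for a tuple $\sigma$ of words whose linear part $N$ expresses the new basis of $C_2(\widetilde W)$ in terms of the old;
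\item $f_{D'}(\Jac(N)\zeta\tens\ \cdot\ )=f_D(\zeta\tens\ \cdot\ )$ for $\zeta\in\Ann(I)$.
\end{enumerate}
\end{proposition}
\proof
By multiplicativity it is enough to treat one move. The loops $x_i$ are carried along, so isotopies and 1-handle slides change nothing. The other moves act on the relators and on the basis by the substitutions in Proposition~\ref{jac}(3), and a slide of a component of $T$ multiplies its class by a conjugate of a relator or of its inverse. This gives (1) and (2). We check (3) in each case.

Interchanging two 2-handles multiplies $f_D$ by the sign $\Psi_{K,K}$, which equals the Jacobian. Reversing one multiplies $f_D$ by $s^{\mp1}$, and $s^2=1$ because $S^2=\id$ on the commutative Hopf algebra $Z$. This is again inverse to the Jacobian.

Any change of base arc is of the form (R4), where $\beta$ follows the new arc and returns along the old one. Let $g$ be the class of $\beta$, so that $r_i$ becomes $g^{-1}r_ig$. Naturality of the coaction gives $\rho_{\bL}\bLam=\bLam\tens\kappa$. By Lemma~\ref{wilson}, the effect on $f_D$ is to multiply $\zeta$ by $g\kappa$. This is inverse to the Jacobian $g\kappa^{-1}$.

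Finally, consider a slide of a component over $L_i$. By the moves already treated, we may assume that the slide doubles $L_i$ and joins the copy to the end of the sliding component. By (R1) and (R2), this composes $\phi$ with $x\tens y\mapsto x_{(1)}\tens x_{(2)}y$. That map fixes $x\tens\bLam$, whether $x$ lies in $\CL$ or in $\bL$. So $f_D$ is unchanged, and the Jacobian is $1$.
\endproof

The next lemma takes the place of a 3-handle. Encircling by a dual curve is also the idea behind the gluing morphism of \cite{CGHP}. Here it is applied to $\bLam$ in place of $\Lambda$.

\begin{lemma}\label{three}
Suppose a 2-handle $U$ of $D$ is a 0-framed unknot. Suppose it bounds a disc which meets the rest of the diagram in just one point, lying on a component $\gamma$ of $T$. Let $U$ be oriented and based along $\gamma$ as in {\rm(R3)}, and assume that the class of $\gamma$ is trivial in $G(R)$. If $D_0$ is the diagram without $U$ and $\gamma$, then
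\[ f_D=f_{D_0}\tens\xi(p\tens\id).\]
\end{lemma}
\proof
The relator of $U$ is trivial, so $D$ and $D_0$ have the same ideal $I$. Slide $U$ along $\gamma$ until it is a small meridian near the end. By (R3), inserting $\bLam$ on $U$ replaces the input of $\gamma$ by its image under $E_\xi$. This lies in $Z$ by Lemma~\ref{selfdual}(2).

By Lemma~\ref{wilson} we may remove $\gamma$ and multiply $\zeta$ by $gE_\xi$, where $g$ is the class of $\gamma$. Modulo $I$ this is $\eps E_\xi=\xi(p\tens\id)$.
\endproof

\section{Invariance under $s$-cobordism and applications}

\subsection{The main theorem}

We need Cerf's theorem in the following form.

\begin{lemma}\label{cerf}
Let $M$ have two decompositions as a 2-handlebody with the same ball $B$, and let $T$ be a bottom tangle in $\partial M$. Add suitable cancelling 1/2-pairs to each decomposition. Then add to each, for some $l\geq 0$, an $l$-component 0-framed unlink of 2-handles, split from everything else.

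The results are two decompositions of one manifold $X$, related by isotopies and slides of 1- and 2-handles. The identification can be chosen to match the tangles $T$. It also matches the spheres $S_1,\dots,S_l\subset\partial X$ formed from the spanning discs of the unknots and copies of their cores.
\end{lemma}
\proof
Any two handle decompositions of $M$ relative to $B$ are related by isotopies, slides, births and deaths. No 0- or 4-handles are needed, and all births can be placed first and all deaths last \cite{Cerf,Kir}, \cite[Section~4.2]{GS}. After the births and before the deaths, we have the two given decompositions with trivial 1/2- and 2/3-pairs added. The number $l$ of 3-handles is the same for both.

Let $X$ be the union of the handles of index at most $2$. During the remaining moves the decomposition of $X$ changes by isotopies and slides. The attaching spheres of the 3-handles move in $\partial X$ by isotopies and slides. By general position, $T$ moves by an isotopy in their complement.

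A slide of $S_i$ over $S_j$ along an arc is realised by sliding the $i$th unknot over the $j$th along the same arc. The band sum of the spanning discs shows that the unlink remains split and 0-framed. Performing these slides on the first decomposition matches the two systems of spheres.
\endproof

\begin{theorem}\label{main}
Let $\CC$ be a unimodular finite ribbon category over an algebraically closed field. Let $W,W'$ be 4-dimensional 2-handlebodies which are smoothly $s$-cobordant relative to their common boundary, and let $T$ be a bottom tangle in that boundary. Then
\[ J_\CC(W,T)=J_\CC(W',T).\]
In particular, $J_\CC(W,T)$ depends only on the oriented diffeomorphism type of the pair $(W,T)$.
\end{theorem}
\proof
The first steps of the proof of the $s$-cobordism theorem are valid in dimension 5, see \cite[Section~7.1]{FQ}. They give the cobordism a decomposition with $k$ 2-handles, $k$ 3-handles and no others. The middle level $M$ is both $W\#k(S^2\times S^2)$ and $W'\#k(S^2\times S^2)$.

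In the first description, let $a_i,a_i^*$ be the two factors of the $i$th summand, with $a_i$ the belt sphere of a 2-handle of the cobordism. In the second, let $b_i^*,b_i$ be the two factors, with $b_i$ the attaching sphere of a 3-handle. We may arrange, and base and orient the spheres, so that the intersection numbers $a_i\cdot b_j\in\Z\pi$ form the identity matrix and $a_i\cdot a_i^*=b_i^*\cdot b_i=1$. For a diffeomorphism one can take $k=0$.

Thus $M$ has two decompositions as a 2-handlebody, obtained from those of $W$ and $W'$ by adding $k$ split 0-framed Hopf links. Apply Lemma~\ref{cerf} to them. The cancelling 1/2-pairs can be absorbed into $W$ and $W'$ without changing $J$.

Let $\gamma_i$ be a small 0-framed meridian of the $i$th added unknot in the first decomposition of $X$. We join it to $B$ and regard it as an additional component of the tangle in $\partial X$. It meets $S_i$ once and misses the other spheres. In both decompositions, we orient and base the $i$th unknot along $\gamma_i$ as in Lemma~\ref{three}. In both it then represents the same element $v_i\in C_2(\widetilde X)$, namely the class of $S_i$ oriented and based by $\gamma_i$.

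We now have two diagrams $D,D'$ of $(X,T\cup\gamma)$, related as in Proposition~\ref{moves}. They give two bases
\[ (u,a,a^*,v),\qquad (u',b^*,b,v)\]
of $C_2(\widetilde X)$, where $u$ and $u'$ are the 2-handles of $W$ and $W'$. The relators are $(r,1,1,1)$ and $(r',1,1,1)$, where $r$ and $r'$ are those of $W$ and $W'$. In particular $I(r)=I(r')=I$. Let $\chi\in\Hom(\one,R)$ be the Jacobian of the change of basis. We compare the two factors of Proposition~\ref{split} in turn.

\smallskip
\emph{The reduced invariants.} Write $f_W$ and $f_{W'}$ for the reduced invariants of the diagrams of $(W,T)$ and $(W',T)$. The class of each $\gamma_i$ is trivial in $D$, so by Proposition~\ref{moves}(1) it is trivial in $G(R)$ in $D'$ as well. Lemma~\ref{three} therefore applies $l$ times to each diagram.

Each Hopf link can be drawn as the same standard clasp. It contributes a morphism $c:K\tens K\to\one$, which is a nonzero multiple of $\omega(\bLam\tens\bLam)$. Hence
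\[ f_D=f_W\tens c^{\tens k}\tens(\xi(p\tens\id))^{\tens l},\qquad f_{D'}=f_{W'}\tens c^{\tens k}\tens(\xi(p\tens\id))^{\tens l}.\]
By Proposition~\ref{factor} the extra factors are nonzero morphisms to $\one$. They are therefore epimorphisms and can be cancelled. Proposition~\ref{moves}(3) now gives
\begin{equation}\label{eqf}
f_{W'}(\chi\zeta\tens\ \cdot\ )=f_W(\zeta\tens\ \cdot\ ),\qquad \zeta\in\Ann(I).
\end{equation}

\smallskip
\emph{The top forms.} We claim that
\begin{equation}\label{eqd}
\delta(r')=\chi\,\delta(r).
\end{equation}
The elements $a_i,a_i^*,b_i,b_i^*,v_i$ are cycles, and $H_2(\widetilde M)=H_2(\widetilde X)/\langle v\rangle$. This module is the orthogonal sum of $H_2(\widetilde W)$ and the hyperbolic summand $\langle a,a^*\rangle$. The intersection numbers $a_i\cdot b_j$ therefore show that
\[ b_j\equiv a_j^*+h_j\mod\langle a,v\rangle,\]
where $h_j$ is a cycle in the span of $u$. Likewise $a_j\equiv b_j^*$ modulo $\langle u',b,v\rangle$.

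Consequently $(u,a,b,v)$ and $(u',a,b,v)$ are also bases. By Proposition~\ref{jac}(2), they arise from the two original bases by changes of Jacobian $1$. So the change between them has Jacobian $\chi$. Define a matrix $N$ by $u'\equiv uN$ modulo $\langle a,b,v\rangle$. Proposition~\ref{jac}(2) gives
\[ \Jac(N)=\chi.\]

It remains to write $r'$ as a tuple of words in $r$ with linear part $N$. Choose a word $\eta_j$ in the letters $u$, with conjugators in $F$, whose linear part is $-h_j$. Let $P\subseteq\pi_1(V)$ be the normal closure of the relators. The relation module $P/[P,P]$ embeds in $C_1(\widetilde W)$, and $h_j$ is a cycle. So the image of $\eta_j(r)$ in $\pi_1(V)$ lies in $[P,P]$. Commutators of words have zero linear part, so we can correct $\eta_j$ to make this image trivial.

Then $\eta_j(r)$ is $\tau$ raised to the sum of the framing parities of the letters of $\eta_j$. That exponent is the value of the Stiefel--Whitney class $w_2$ on $h_j$. It is zero, because $w_2$ vanishes on the framed spheres $a_i,a_i^*,b_i,v_i$. So $\eta_j(r)=1$ in $F$.

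By Proposition~\ref{moves}(2), there are words $\sigma_j(u,a,a^*,v)$ with linear parts $u'_j$ such that $r'_j=\sigma_j(r,1,1,1)$. Put
\[ w_j(u)=\sigma_j(u,1,\eta(u),1).\]
Then $w(r)=r'$. Since $a_j^*\equiv-h_j$ modulo $\langle a,b,v\rangle$, the linear part of $w$ is $N$. Proposition~\ref{jac}(4) gives $\delta(r')=\Jac(w)\delta(r)$. Here $\Jac(w)\equiv\chi$ modulo $I$, and $I$ kills $\delta(r)$. This proves (\ref{eqd}).

\smallskip
By Proposition~\ref{split} together with (\ref{eqf}) and (\ref{eqd}),
\[ J(W',T)=f_{W'}[\delta(r')]=f_{W'}[\chi\,\delta(r)]=f_W[\delta(r)]=J(W,T).\qedhere\]
\endproof

\subsection{Consequences and the symmetric case}

The first consequence is immediate from Theorem~\ref{main}.

\begin{corollary}
No invariant $J_\CC$ separates two 2-handlebody decompositions of the same oriented 4-manifold. In particular, $J_\CC=1$ on every decomposition of the 4-ball without 3- or 4-handles, including those of {\rm\cite{Gom}}.
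\end{corollary}

The second says that these invariants do not see exotic smooth structure, for instance that produced by a cork.

\begin{corollary}\label{homeo}
Let $W\to W'$ be an orientation-preserving homeomorphism of 2-handlebodies which is a diffeomorphism on the boundary and carries $T$ to $T'$. If $H_1(W;\Z/2)=0$, then $J_\CC(W,T)=J_\CC(W',T')$ for all $\CC$.
\end{corollary}
\proof
The homeomorphism gives $W\times[0,1]$ a smooth structure near its boundary, with ends $W$ and $W'$. In dimension 5, the only obstruction to extending this structure is the Kirby--Siebenmann class \cite{KS}. It lies in
\[ H^4(W\times[0,1],\partial;\Z/2)\cong H_1(W;\Z/2)=0.\]
The resulting smooth cobordism is topologically a product. It is therefore an $s$-cobordism, by the topological invariance of Whitehead torsion \cite{Cha}. Now apply Theorem~\ref{main}.
\endproof

\begin{example}
Let $\CC$ be symmetric with trivial twist. Then $Z=\CL$, $\bL=K=\one$ and $\delta=\Lambda$. Taking the $x_i$ to be the loops through the 1-handles, we have
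\[ J(W)=\lambda^{\tens a}\delta(r).\]
This depends only on the presentation of $\pi_1(W)$ and is invariant under the Andrews--Curtis moves.

Suppose the presentation is a balanced one of the trivial group. Then $I(r)=I(x)$ and $R=\one$. Proposition~\ref{jac}(4) gives $J(W)=\Jac(N)$, where $N\in GL_a(\Z)$ is the matrix of exponent sums. This group is generated by elementary matrices and sign changes, which here have Jacobian $1$. So $J(W)=1$. Thus no unimodular finite symmetric tensor category, in any characteristic, obstructs the Andrews--Curtis conjecture in this way.

The Jacobian is not always trivial. Let $\CC$ be the category of representations of the supergroup $\Z/2\ltimes\mathbb{C}^{0|d}$, with $d>0$ even and with $\Z/2$ acting by parity. Then $\delta$ is the volume form of the exterior algebra on $d$ generators, supported on the identity component. For an integer matrix $N$ we have $\Jac(N)=\det(N)^d$. So a rational homology ball with $H_1(W)$ of odd order has
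\[ J(W)=|H_1(W)|^d,\]
while $J(W\natural(S^2\times D^2))=0$. This is the familiar appearance of torsion in invariants built from exterior algebras. In Theorem~\ref{main}, the hypothesis on Whitehead torsion is what controls the corresponding factor.
\end{example}

Our results do not decide the Gompf or Andrews--Curtis conjectures. They show that the invariants $J_\CC$ cannot supply the required obstruction. Finiteness of $\CC$ was used throughout Section~2, and the argument says nothing about invariants of another kind, such as the Khovanov skein modules which detect exotic pairs in \cite{RW}. We have also not treated homeomorphisms with nonzero smoothing obstruction in $H_1(W;\Z/2)$.

\end{document}
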